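\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\m}{\mathfrak m}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Dd}{\mathfrak D}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\F}{\mathbb F_p}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Hopf braces and sums of nilpotent Lie algebras in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kegel asked in 1963 whether a Lie ring that is the sum of two nilpotent subrings is solvable. For algebras over a field this is false in characteristic $2$, and in odd characteristic it is known in finite dimension. We prove it in every odd characteristic $p$, with no finiteness assumption, and show that the derived length is bounded in terms of $p$ and of the nilpotency classes. This settles Kegel's problem over all fields of positive characteristic. As an application, a primitively generated Hopf brace in odd characteristic whose multiplicative Hopf algebra is nilpotent has a solvable additive Hopf algebra.
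\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Hopf brace \cite{AGV} is a coalgebra with two compatible Hopf algebra structures, an additive one $H^{\cdot}$ and a multiplicative one $H^{\bullet}$. Gran and Sciandra \cite{GS} showed that the cocommutative ones form a semi-abelian category, in which skew braces and primitive Hopf braces are two basic families. In both families one can ask whether nilpotency of $H^{\bullet}$ forces solvability of $H^{\cdot}$. For skew braces a counterexample has just been obtained from products of nilpotent groups \cite{EF}. For primitive Hopf braces the question leads to a problem of Kegel \cite{Kegel} (see \cite{Zus}): is a Lie algebra $L=A+B$ solvable whenever the subalgebras $A$ and $B$ are nilpotent?

In finite dimension the answer is positive in characteristic $0$ by Goto \cite{Goto}, in characteristic $p>5$ by Zusmanovich \cite{Zus}, and for all $p>2$ by Panyukov \cite{Pan}. Petravchuk \cite{Pet88} found a counterexample for $p=2$. In arbitrary dimension, It\^o's argument \cite{Ito} covers two abelian summands. Outside characteristic $2$, Petravchuk \cite{Pet91} treated an abelian summand together with one of class two, and Honda and Sakamoto \cite{HS} proved local solvability for certain locally finite algebras.

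The purpose of this paper is to give a positive answer in every odd characteristic, for all dimensions and all nilpotency classes (Theorem \ref{main}). The classes may be arbitrarily large compared with $p$.

Our strategy has a loose parallel in \cite{GS}. There, one of the two products is forgotten, a construction is performed with the other, and the result turns out to respect both. This is how the equality $H\cdot K^{+}=H\bullet K^{+}$ produces quotients, and how a Hopf brace is split into a primitive and a group-like part. Here we use one summand at a time and extract the toral part of its action. The other summand bounds the rank of this torus, and the normalizer of the algebra generated by the two tori inherits the factorization. The proof of Theorem \ref{main} uses no theorem of \cite{GS}.

We first reduce to ``critical'' algebras (Proposition \ref{exist}). In these the weights of a summand have bounded rank (Proposition \ref{rank}), which allows us to construct a toral element centralizing each summand (Proposition \ref{two}). The resulting tori give rise to a finite-dimensional factorized algebra (Proposition \ref{finite}). Panyukov's theorem applies to it, and a comparison of eigenvalues concludes the proof. In the last section we answer the question on primitive Hopf braces in every positive characteristic (Theorem \ref{braces}).

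Several ideas are borrowed. Lemma \ref{keg} is a variant of Kegel's theorem on associative rings, and critical algebras resemble Kemer's verbally prime algebras. Proposition \ref{selective} is a selective nilpotency condition in the spirit of \cite{KMS}. Proposition \ref{algebraic} combines the Razmyslov--Zubrilin trace construction \cite{Raz} with Amitsur's cardinality argument. The use of the normalizer imitates a lemma of Wielandt on products of groups (see \cite{AFG}), and almost elements are adapted from \cite{GR}. \medskip

\noindent\textit{Notations and conventions}. Until Theorem \ref{main}, $\Bbbk$ is an uncountable algebraically closed field of characteristic $p>2$, and $\ot=\ot_{\Bbbk}$. We write $\gamma_n(L)$ and $L^{(n)}$ for the lower central and derived series. A space $X$ of operators \emph{acts nilpotently} on $M$ if $X^nM=0$ for some $n$. A \emph{word} of length $n$ is a multilinear Lie monomial, seen as a map $L^{\ot n}\to L$, and $w_n=[x_1,\dots,x_n]$ is the left-normed one. We fix $c\ge1$. A \emph{nilpotent factorization} is a Lie algebra $L=A+B$, where $A$ and $B$ are subalgebras of class at most $c$. An inclusion involving indices $K$ and $K'$ is asserted for every $K$ and every $K'$ sufficiently large with respect to $K$.

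\section{Preliminaries}

\noindent\textbf{Sums of subalgebras}. If $L=A+B$, then any subalgebra $P\supseteq B$ equals $(A\cap P)+B$. Moreover, $U=U(L)$ equals $U(A)U(B)$, so its augmentation ideal is $U^+=AU+UB$.

\begin{lemma}\label{keg}
Let $L=A+B$. If the subalgebras $A$ and $B$ act nilpotently on an $L$-module, then so does $L$.
\end{lemma}
\begin{proof}
Put $A_i=UA^iU$ and $B_j=UB^jU$. Since $U^+=AU+UB$, we have
\[(A_i+B_{j+1})\,U^+\,(A_{i+1}+B_j)\subseteq A_{i+1}+B_{j+1}.\]
By induction on $i+j$, each $A_i+B_j$ contains a power of $U^+$.
\end{proof}

\begin{lemma}\label{asc}
Let $L=A+B$ be a nilpotent factorization in which $B$ acts nilpotently on $L$. Put $P_0=B$, let $P_{\alpha+1}$ be the normalizer of $P_\alpha$, and take unions at limit ordinals. Then $P_{\alpha+1}=P_\alpha+(A\cap P_{\alpha+1})$, and the chain reaches $L$.
\end{lemma}
\begin{proof}
Let $P\supseteq B$ be a proper subalgebra. Both $B$ and $A\cap P$ act nilpotently on $L/P\cong A/(A\cap P)$. By Lemma \ref{keg} so does $P$, hence $P$ is smaller than its normalizer.
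\end{proof}

A derivation $s$ is \emph{toral} if $s^p=s$, and a \emph{torus} $T$ is the span of finitely many commuting toral derivations. It grades $L$ by a finite elementary abelian $p$-group. If $W=T(L)$ is the sum of the components of nonzero degree, the ideal generated by $W$ is
\[I(T)=W+[W,W].\]
We use the same terminology for elements of $L$, through $\ad$.

We shall need three known theorems, each valid over any field of odd characteristic.

\begin{theorem}\label{known}
\begin{itemize}
\item[1)] \cite{Pan} A finite-dimensional Lie algebra that is the sum of two nilpotent subalgebras is solvable.
\item[2)] \cite{BZ} A Lie algebra graded by a finite abelian group satisfies a nontrivial polynomial identity if its component of degree zero does.
\item[3)] \cite{Zel} A finitely generated Lie algebra with a nontrivial polynomial identity is nilpotent if all commutators in its generators, including the generators, are $\ad$-nilpotent.
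\end{itemize}
\end{theorem}

\noindent\textbf{Almost elements}. We shall have to divide by scalars that may all be nilpotent, although they generate a non-nilpotent ideal. Let $\m$ be a commutative $\Bbbk$-algebra, not necessarily unital, and let $\Oo=\Bbbk\oplus\m$. An $\Oo$-module $X$ is \emph{torsion-free} if $\m x=0$ implies $x=0$. It then embeds in the torsion-free module
\[X_*=\varinjlim_j\mathrm{Hom}_{\Oo}(\m^j,X),\]
and each $x\in X_*$ satisfies $\m^jx\subseteq X$ for some $j$.

An $\Oo$-multilinear map $f\colon(\m^j)^{n}\to X$ satisfies $\epsilon'_1\cdots\epsilon'_nf(\epsilon)=\epsilon_1\cdots\epsilon_nf(\epsilon')$. Hence $f(\epsilon)=\epsilon_1\cdots\epsilon_nx$ for a unique $x\in X_*$. In particular, $\Oo$-multilinear operations and their identities extend from $X$ to $X_*$. Although $(-)_*$ need not preserve surjections, $p$-th powers can be lifted.

\begin{lemma}\label{lift}
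Let $E$ be an associative $\Oo$-algebra and $Z$ a central ideal with $Z^2=0$. Suppose that $E$ and $E/Z$ are torsion-free. For every $x\in(E/Z)_*$, the element $x^p$ has a canonical lift to $E_*$.
\end{lemma}
\begin{proof}
Let $\m^jx\subseteq E/Z$. For $\epsilon_0,\dots,\epsilon_p\in\m^j$ choose lifts $a_i\in E$ of $\epsilon_ix$, and put
\[f(\epsilon_0,\dots,\epsilon_p)=\sum_{l=0}^{p}\epsilon_l\prod_{i\ne l}a_i.\]
Adding $z\in Z$ to one $a_i$ changes this by $z$ times a sum of $p$ elements that are congruent modulo $Z$, hence by zero. Thus $f$ is well defined and $\Oo$-multilinear. The corresponding element of $E_*$ lifts $(p+1)x^p=x^p$.
\end{proof}

\section{Reduction to critical algebras}

Let $L$ be a Lie $\Oo$-algebra, and let a group $\Gamma$ act on $\m$ and $L$ by compatible $\Bbbk$-algebra automorphisms. A subspace is \emph{invariant} if it is a $\Gamma$-stable $\Oo$-submodule. The summands of a factorization are then required to be invariant.

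\begin{definition}
The algebra $L$ is \emph{critical} if it is torsion-free, has at most countable dimension over $\Bbbk$, and has nonzero invariant subspaces $I_0\supseteq I_1\supseteq\cdots$ such that:
\begin{itemize}
\item[1)] $I_d$ is a finitely generated $\Bbbk\Gamma$-module with zero centralizer, and $I_{d+1}\subseteq[I_d,I_d]$;
\item[2)] every nonzero invariant ideal contains some $I_d$.
\end{itemize}
\end{definition}

Nonzero invariant ideals are then non-solvable and have zero centralizer.

Regard a nilpotent factorization over $\Oo$ as a two-sorted algebra $(L,\m)$ with $\Bbbk$-multilinear operations. Add $\Bbbk$-linear projections onto $A$ and onto $B$, and a linear map $\pi$ with $\pi x\in A$ and $x-\pi x\in B$. Being a nilpotent factorization is now expressed by identities. We may also add a constant $s\in L$ and a linear map $t\colon\m\to L$. Let $(F,\m_F)$ be the free algebra, on countably many generators of each sort, in the variety generated by this structure. Let $\Gamma$ be its automorphism group.

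\begin{proposition}\label{exist}
Let $J(-)$ denote the span of the values of a finite set of multilinear terms. Suppose that $J(F)$ is a submodule with $\m_F^j[F,J(F)]\subseteq J(F)$ for some $j$, and that $\m^lJ(L)^{(d)}\neq0$ for all $l,d$. Then $F$ has a critical quotient in which the image of $J(F)$ is nonzero.
\end{proposition}
\begin{proof}
Put $I_0=\m_F^jJ(F)$ and $I_{d+1}=\m_F[I_d,I_d]$. These invariant subspaces are nonzero and decreasing, and $\m_F^j[F,I_d]\subseteq I_d$. Each is spanned by the values of finitely many multilinear terms $w$.

Given a value $w(f_1,\dots,f_n)$, choose free generators $y_i$ not occurring in any $f_l$. For $S\subseteq\{1,\dots,n\}$ there is an automorphism sending $y_i$ to $y_i+f_i$ for $i\in S$ and fixing the other generators. The given value is an alternating sum of the images of $w(y_1,\dots,y_n)$ under these automorphisms. Hence $I_d$ is a finitely generated $\Bbbk\Gamma$-module.

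By Zorn's lemma we can factor out an invariant ideal that is maximal among those containing no $I_d$. The quotient satisfies 2). The annihilator of $\m_F$ in it is an invariant ideal containing no $I_d$, so it is zero. The centralizer of $I_d$ is then an invariant ideal, since $\m_F^j[F,I_d]\subseteq I_d$. It contains no $I_{d'}$, so it is zero as well.
\end{proof}

The quotient is a nilpotent factorization, and inherits the Lie identities in variables from $L$, $A$, $B$ and $\m$. When no scalars are given, we apply the proposition with $\m=\Bbbk$.

\begin{proposition}\label{Q}
A nilpotent factorization in which $B$ acts nilpotently on $L$ is solvable.
\end{proposition}
\begin{proof}
Otherwise, by Proposition \ref{exist} with $J(L)=L$, we may assume that $L$ is critical. The subalgebras $P_\alpha$ of Lemma \ref{asc} are $\Gamma$-stable. Take the least $\alpha$ such that $P_\alpha$ contains some $I_d$. It is not a limit, as $I_d$ is finitely generated. It is not a successor, as $P_{\beta+1}/P_\beta$ is nilpotent. Finally it is not $0$, as $B$ is nilpotent.
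\end{proof}

A \emph{pro-ideal} is a decreasing sequence of invariant subspaces $U_K$ with $[L,U_{K'}]\subseteq U_K$. It is \emph{nonzero} if all its terms are.

\begin{lemma}\label{pro}
In a critical algebra, every term of a nonzero pro-ideal has zero centralizer. Hence the termwise bracket of two nonzero pro-ideals is a nonzero pro-ideal.
\end{lemma}
\begin{proof}
The union of the centralizers of the $U_K$ is an invariant ideal. If it is nonzero, it contains some $I_d$. By finite generation $I_d$ centralizes a single $U_K$, which is then zero.
\end{proof}

\begin{lemma}\label{schur}
Let $I\ne0$ be an invariant ideal of a critical algebra $L$. Every $\Oo$-linear $\Gamma$-equivariant map of $L$-modules $\psi\colon I\to L$ is multiplication by an element of $\Bbbk$.
\end{lemma}
\begin{proof}
We have $[\psi x,y]=\psi[x,y]=[x,\psi y]$ on $I$. So the image of $\psi-\kappa$ centralizes its kernel, and it suffices to find $\kappa\in\Bbbk$ for which this kernel is nonzero.

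Suppose there is none. The image of each $\psi-\kappa$ then contains some $I_d$, with the same $d$ for uncountably many $\kappa$. Fix $0\ne v\in I_d$ and write $v=(\psi-\kappa)v_\kappa$. There is a nontrivial relation $\sum\mu_\kappa v_\kappa=0$, with $n$ terms, say. Bracket it with $\prod_\kappa(\psi-\kappa)y$, which is defined for $y\in I^{(n)}$. We get $[v,f(\psi)y]=0$, where $f(X)=\sum_\kappa\mu_\kappa\prod_{\kappa'\ne\kappa}(X-\kappa')\ne0$. As $f$ splits, $f(\psi)I^{(n)}$ is a nonzero invariant ideal. Thus $v=0$, a contradiction.
\end{proof}

\section{Weights have bounded rank}

No weight space decomposition is available at this stage, so we set up a substitute. Let $C$ be a nilpotent Lie algebra and $C_1\supseteq[C,C]$ an ideal. We only consider $C^{\oplus n}$-modules on which $C_1^{\oplus n}$ acts nilpotently.

Give \emph{depth} at least $2l-1$ to the elements of $(C_1\cap\gamma_l(C))^{\oplus n}$, depth $0$ to the elements outside $C_1^{\oplus n}$, and add depths in products. Replacing two adjacent factors by their commutator raises the depth. On a given module, all products of sufficiently large depth vanish, since they have many factors in the ideal $C_1^{\oplus n}$.

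For $u\in\F^n$, an element of \emph{type} $u$ is one of the form $(u_1z,\dots,u_nz)$ with $z\in C$. For $\Sigma\subseteq\F^n$, let $\Sigma^K$ be the ideal of $U(C^{\oplus n})$ spanned by the products of elements of $C^{\oplus n}$ in which one can mark, disjointly, $K$ factors of type $u$ for each $u\in\Sigma$.

\begin{lemma}\label{calc}
\begin{itemize}
\item[1)] If every subgroup of $\F^n$ disjoint from $\Sigma$ is disjoint from one of $\Sigma_1,\dots,\Sigma_l$, then $\Sigma^{K'}\subseteq\Sigma_1^K+\dots+\Sigma_l^K$.
\item[2)] On a given module, every element of $\Sigma^{K'}$ acts as a sum of products that begin with $K$ factors of each type $u\in\Sigma$, in any prescribed order. The same holds with ``end'' in place of ``begin''.
\end{itemize}
\end{lemma}
\begin{proof}
1). For each choice of vectors $u^i\in\Sigma_i$, the subgroup they generate contains some $u\in\Sigma$. Reserve for this choice $lK$ marked factors of type $u$, and expand each as a sum of elements of types $u^1,\dots,u^l$. In every resulting product and for every choice, some $u^i$ occurs $K$ times. Hence there is an $i$ such that every type in $\Sigma_i$ occurs $K$ times.

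2). Interchanging adjacent factors produces an error term of larger depth, with at most two marked factors lost. The claim follows by descending induction on the depth.
\end{proof}

When applying 1), we write $\lambda_i$ for the class of the basis vector $e_i$ modulo the subgroup. For a set $S$ of indices, let $\Sigma_S$ consist of the nonzero vectors supported on $S$. A subgroup is disjoint from $\Sigma_S$ precisely when the $\lambda_i$, $i\in S$, are linearly independent.

Now let $C$ act on $L$ by derivations, with $C_1$ acting nilpotently. A map $f\colon L^{\ot n}\to L$ is \emph{$\Sigma$-null} if $f(\Sigma^KL^{\ot n})=0$ for some $K$. A word with a $\Sigma$-null subword is $\Sigma$-null. If $m\colon L^{\ot n}\to L^{\ot(n-1)}$ brackets two arguments and $m^*$ repeats the corresponding coordinate, Lemma \ref{calc} 2) gives
\begin{equation}\label{merge}
m\big((m^*\Sigma)^{K'}L^{\ot n}\big)\subseteq\Sigma^KL^{\ot(n-1)}.
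\end{equation}

\begin{proposition}\label{selective}
Let $L=A+B$ be a nilpotent factorization. If $C$ preserves $B$ and acts nilpotently on it, then $w_{c+1}$ is $\Sigma_{\{1,\dots,c+1\}}$-null.
\end{proposition}
\begin{proof}
Put $n=c+1$ and $w=w_n$. Let $C^{\oplus(1+n)}$ act on $\mathrm{Hom}(L^{\ot n},L)$ by
\[(z_0,\dots,z_n)f=z_0\circ f-f\circ(z_1,\dots,z_n).\]
Choose a linear map $\beta\colon L\to B$ with $x-\beta x\in A$. Since $w\circ(1-\beta)^{\ot n}=0$, we have $w=\sum_{S\ne\emptyset}\pm\,w\circ\beta_S$, where $\beta_S$ applies $\beta$ to the arguments in $S$.

Put $u_S=e_0+\sum_{i\notin S}e_i$. For $g\colon L^{\ot S}\to B^{\ot S}$, the element of type $u_S$ given by $z$ sends $w\circ(g\ot1)$ to $w\circ(zg\ot1)$. Since $C$ acts nilpotently on $B^{\ot S}$, Lemma \ref{calc} 2) shows that $\{u_S\}^K$ kills $w\circ\beta_S$ for large $K$. So $w$ is killed both by $\{u_\emptyset\}^K$ and by $\{u_S\mid S\neq\emptyset\}^K$. A subgroup containing no $u_\emptyset-u_S$ with $S\ne\emptyset$ is disjoint from one of these two sets. Now apply Lemma \ref{calc} 1).
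\end{proof}

In the rest of this section $L$ is critical, $C$ is a $\Gamma$-stable algebra of $\Oo$-linear derivations, and the conclusion of Proposition \ref{selective} is assumed. For $q\ge1$ put
\[U_K^q=\sum w(\Sigma_S^KL^{\ot n}),\]
the sum ranging over words $w$ of length $n\le2q$ and sets $S$ of $q$ arguments.

\begin{lemma}\label{short}
For a word $w$ of any length $n$ and $|S|=q$, we have $w(\Sigma_S^{K'}L^{\ot n})\subseteq U^q_K$. In particular, $(U_K^q)_K$ is a pro-ideal.
\end{lemma}
\begin{proof}
We use induction on $n>2q$. For each $i$, the Jacobi identity gives $w=\sum_{j\ne i}w_{ij}\circ m_{ij}$, where $m_{ij}$ brackets the arguments $i$ and $j$, and $w_{ij}$ is a combination of shorter words. By \eqref{merge} and Lemma \ref{calc} 1), it suffices to prove the following: if the $\lambda_l$, $l\in S$, are independent, there is an $i$ such that, for every $j\neq i$, replacing $\lambda_i,\lambda_j$ by their sum leaves a family of rank at least $q$.

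Take $i\notin S$. The rank can drop below $q$ only if $j\in S$ and $i$ is the unique index outside $S$ with $\lambda_i\notin\langle\lambda_l\mid l\in S\setminus\{j\}\rangle$. This excludes at most $q$ of the $n-q>q$ candidates.
\end{proof}

\begin{proposition}\label{rank}
Suppose that $C$ does not act nilpotently on $L$. Let $r$ be the largest integer such that $w_r$ is not $\Sigma_R$-null, where $R=\{1,\dots,r\}$. Then $1\le r\le c$, and every word is $\Sigma_S$-null for every set $S$ of $r+1$ arguments.
\end{proposition}
\begin{proof}
The bounds on $r$ are clear. We claim that $g=[x_1,\dots,x_n]$ is $\Sigma_{R\cup\{i\}}$-null for $r<i\le n$, and argue by induction on $n$ and then on $i$. Moving $x_i$ next to $x_r$ expresses $g$ as a word containing $[x_1,\dots,x_r,x_i]$, plus shorter left-normed words having an argument $[x_j,x_i]$ with $r<j<i$. Hence $g$ is null for
\[\Sigma_{R\cup\{i\}}\cup\bigcup_{r<j<i}m_{ij}^*\Sigma_{R\cup\{j\}}.\]
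It is also null for each $\Sigma_{R\cup\{j\}}$ with $r<j<i$. If $\lambda_1,\dots,\lambda_r,\lambda_i$ are independent, then either some such $\lambda_j$ lies outside $\langle\lambda_1,\dots,\lambda_r\rangle$, or all the $\lambda_i+\lambda_j$ do. The claim follows from Lemma \ref{calc} 1).

For any word $w$, the word $[w_r,w]$ is a combination of words like $g$. Among $r+1$ independent classes, one lies outside $\langle\lambda_1,\dots,\lambda_r\rangle$. Thus $[w_r(\Sigma_R^KL^{\ot r}),U_K^{r+1}]=0$ for large $K$. By Lemma \ref{pro} some $U_K^{r+1}$ is zero, and Lemma \ref{short} concludes the proof.
\end{proof}

An element is \emph{$p$-algebraic} if it is a root of a nonzero polynomial $\sum\kappa_jX^{p^j}$ over $\Bbbk$.

\begin{proposition}\label{algebraic}
If $C=\Bbbk\sigma$ and $\sigma$ commutes with $\Gamma$, then $\sigma$ is $p$-algebraic.
\end{proposition}
\begin{proof}
We may assume that $\sigma$ is not nilpotent. Let $r$ be as above, so that $U_K=U^r_K$ is a nonzero pro-ideal. Here $U(C^{\oplus n})=\Bbbk[\xi_1,\dots,\xi_n]$. Write $\xi_u=\sum u_i\xi_i$ and, for $|S|=r$,
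\[\Delta_S=\prod_{u\in\Sigma_S}\xi_u,\qquad f_S(X)=X\prod_{u\in\Sigma_S}(X-\xi_u)=\sum_{j=0}^r\psi_{j,S}X^{p^j}.\]
By Proposition \ref{rank}, at a zero of the annihilator of a word the coordinates span an $\F$-space of dimension at most $r$. So the polynomials $\Delta_Sf_S(\xi_i)$ and $\Delta_S\Delta_{S'}(\psi_{j,S}-\psi_{j,S'})$ vanish there. By the Nullstellensatz, for some power $N$ of $p$ their $N$-th powers annihilate all words of length at most $4r+1$.

For a generator $v=w(\Delta_S^N\tau)$ of $U_N$ put $\psi_jv=w(\Delta_S^N\psi_{j,S}^N\tau)$. Taking $N$-th powers is additive, so for generators $v,v'$ and $y\in L$ we obtain
\[[\psi_jv,v']=[v,\psi_jv'],\qquad[[y,\psi_jv],v']=[[y,v],\psi_jv'],\qquad\sum_j[\sigma^{Np^j}y,\psi_jv]=0.\]
As $U_N$ has zero centralizer, the first identity shows that $\psi_j$ is a well-defined linear map $U_N\to L$. It is $\Oo$-linear and $\Gamma$-equivariant. The first two identities give $\psi_j[y,v]=[y,\psi_jv]$ whenever $v$ and $[y,v]$ lie in $U_N$.

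Let $u\in U(L)$, and let $v'\in U_K$ with $K$ large with respect to the degree of $u$. Using Sweedler's notation and the antipode $\mathcal S$, for $v\in U_N$ we get
\[[u\psi_jv,v']=u_1[\psi_jv,\mathcal S(u_2)v']=u_1[v,\mathcal S(u_2)\psi_jv']=[uv,\psi_jv'].\]
Since $U_K$ has zero centralizer, $uv\mapsto u\psi_jv$ is therefore well defined on the ideal generated by $U_N$. By Lemma \ref{schur} it is a scalar $\kappa_j$, and $\kappa_r=1$. The third identity now gives $\sum_j\kappa_j\sigma^{Np^j}=0$.
\end{proof}

\section{Construction of two toral elements}

In characteristic $p$ a summand may act non-nilpotently although each of its elements is $\ad$-nilpotent. We obtain a toral derivation by adjoining the missing eigenvalues as new scalars.

\begin{lemma}\label{create}
Let $L=A+B$ be a critical nilpotent factorization. There are a commutative algebra $\m'$, a torsion-free nilpotent factorization $L'=A'+B'$ over $\Oo'=\Bbbk\oplus\m'$, and an $\Oo'$-linear toral derivation $t$ of $L'_*$, such that $t(B')=0$, $\m't(L')\subseteq L'$, and $I(t)$ is not solvable.

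If $s\ne0$ is a $\Gamma$-fixed toral element of the centre of $A$, we can also arrange that the centre of $A'$ contains a toral element $s'$ such that $[I(s'),I(t)]$ is not solvable.
\end{lemma}
\begin{proof}
By Proposition \ref{Q}, $B$ does not act nilpotently. Let $C$ be the last term of its lower central series that does not act nilpotently, and let $C_1$ be the next term. Propositions \ref{selective} and \ref{rank} apply and give $r$ and $R$.

Let $P$ be the commutative algebra $U((C/C_1)^{\oplus r})$, and let $\q$ be the image of $\Sigma_R^1$ in it. Then $L_P=L\ot P$ is a $C^{\oplus(1+r)}$-module, with coordinates $0,1,\dots,r$. For $\alpha\in\F^r$ put
\[u_\alpha=e_0-\alpha,\qquad Q=\{u_\alpha\mid\alpha\in\F^r\},\qquad Q_\alpha=Q\setminus\{u_\alpha\},\]
\[E_K=Q^KL_P+[L_P,Q^KL_P],\qquad G_{\alpha,K}=Q_\alpha^KL_P.\]
The spaces $E_K$ and $G_{\alpha,K}$ are $C^{\oplus(1+r)}$-submodules. \smallskip

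\noindent\emph{Step 1: some inclusions}. Apply Lemma \ref{calc} to the bracket $L\ot L\ot P\to L_P$, and call $\lambda,\lambda'$ the classes of its first two coordinates. If $\lambda\notin\langle\lambda_1,\dots,\lambda_r\rangle$, the same holds for $\lambda'$ or for $\lambda+\lambda'$. Hence $[L_P,Q^{K'}L_P]\subseteq Q^KL_P+[Q^KL_P,Q^KL_P]$, and the Jacobi identity gives
\begin{equation}\label{e1}
[L_P,E_{K'}]\subseteq E_K.
\end{equation}
Next, consider a subgroup disjoint from $Q_\alpha$ in the first coordinate and from $Q_\beta$ in the second. Either it is disjoint from $Q$ in one of these coordinates, or $\lambda,\lambda'$ are the classes of $\alpha,\beta$ and $\lambda_1,\dots,\lambda_r$ are independent. Thus
\begin{equation}\label{e2}
[G_{\alpha,K'},G_{\beta,K'}]\subseteq G_{\alpha+\beta,K}+E_K.
\end{equation}
A subgroup disjoint from $\Sigma_R$ contains at most one $u_\alpha$. Therefore
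\begin{equation}\label{e3}
\q^{K'}L_P\subseteq\sum_\alpha G_{\alpha,K},\qquad\q^{K'}C^{K'}L_P\subseteq\sum_{\alpha\ne0}G_{\alpha,K},\qquad\Sigma_R^{K'}\subseteq\{u_\alpha\}^K+Q_\alpha^K.
\end{equation}
Since $C$ acts nilpotently on $B$, the last inclusion, for $\alpha=0$, gives
\begin{equation}\label{e4}
\q^{K'}(B\ot P)\subseteq G_{0,K}.
\end{equation}

\noindent\emph{Step 2: there is $K_0$ such that $\q^lX\not\subseteq E_{K_0}$ for all $l$ and all subspaces $X\subseteq L$ with zero centralizer}. Put $Y_h=(C_1^{\oplus r})^hL^{\ot r}$, and take the largest $h$ such that $w_r(\Sigma_R^KY_h)\ne0$ for all $K$. Let $Y=\Sigma_R^{K_0}Y_h$, with $K_0$ large. Moving an element of $C_1^{\oplus r}$ to the right of a product costs at most $c$ marked factors, so $w_r(C_1^{\oplus r}Y)=0$. Hence $w_r$ induces a map $v$ from the $P$-module $\overline Y=Y/C_1^{\oplus r}Y$ to $L$. By Lemma \ref{calc} 2), $v(\q^l\overline Y)\neq0$ for all $l$.

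Consider the $P$-balanced pairing
\[L_P\times\overline Y\to L,\qquad(x\ot f,y)\mapsto[x,v(fy)].\]
By Proposition \ref{rank}, the words $[x_0,w_r]$ and $[[x',x_0],w_r]$ are $\Sigma_{R\cup\{0\}}$-null, hence $(Q\cup\Sigma_R)$-null. So the pairing vanishes on $E_{K_0}$ if $K_0$ is large. An inclusion $\q^lX\subseteq E_{K_0}$ would then give $[X,v(\q^l\overline Y)]=0$. \smallskip

\noindent\emph{Step 3: the algebra $L'$}. Call a sequence $(x_i)$ in $L_P$ \emph{negligible} if for every $K$ there is an $l$ with $\q^lx_i\subseteq E_K$ for almost all $i$. By \eqref{e1} these sequences form an ideal of $L_P^{\mathbb N}$. Let $L'$ be the quotient, and let $A'$ and $B'$ be the images of $(A\ot P)^{\mathbb N}$ and $(B\ot P)^{\mathbb N}$. Let $\m'$ consist of the sequences in $P$ tending $\q$-adically to zero.

If $x$ is not negligible, there are $K$ and $i_1<i_2<\cdots$ with $\q^{2l}x_{i_l}\not\subseteq E_K$. Choose $\epsilon_{i_l}\in\q^l$ with $\q^l\epsilon_{i_l}x_{i_l}\not\subseteq E_K$, and put $\epsilon_i=0$ for the other indices. Then $\epsilon x$ is not negligible. So $L'$ is torsion-free.

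Let $N_\alpha\subseteq L'$ consist of the classes of the sequences with $x_i\in G_{\alpha,K_i}$ and $K_i\to\infty$. By \eqref{e2}--\eqref{e4},
\[[N_\alpha,N_\beta]\subseteq N_{\alpha+\beta},\qquad\m'L'\subseteq\sum_\alpha N_\alpha,\qquad\m'B'\subseteq N_0.\]
The sum is direct. Indeed, suppose that a sum $\sum_\alpha x^\alpha$ of such sequences is negligible, and fix $K$. For some $l$ and almost all $i$, both $\{u_\alpha\}^K$ and $Q_\alpha^K$ map $\q^lx_i^\alpha$ into $E_K$. For $Q_\alpha^K$ this holds because $Q_\alpha^KG_{\beta,K}\subseteq E_K$ when $\beta\ne\alpha$. By \eqref{e3}, $x^\alpha$ is negligible.

Thus $L'_*=\bigoplus_\alpha(N_\alpha)_*$ is graded by $\F^r$. The coordinates of the grading are toral derivations $t_1,\dots,t_r$, with $t_j(B')=0$ and $\m't_j(L')\subseteq L'$. Let $T$ be their span. \smallskip

\noindent\emph{Step 4: non-solvability}. If $s$ is given, let $s'$ be the constant sequence $s$, and put $I=I(s)\subseteq L$ and $I'=I(s')\subseteq L'_*$. Otherwise put $I=L$ and $I'=L'_*$. Fix $d$. By Lemma \ref{pro}, each $[I,U^1_i]^{(d)}$ has zero centralizer.

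The space $U_i^1$ is spanned by elements $y$ and $[x,y]$ with $y\in C^iL$, while $I(s)$ is spanned by elements $[s,x]$ and $[[s,x],[s,x']]$. So $[I,U^1_i]^{(d)}$ is spanned by monomials of finitely many shapes, independent of $i$. By Step 2 one of these monomials, say $x_i$, satisfies $\q^ix_i\not\subseteq E_{K_0}$. Then $(x_i)$ is not negligible.

By \eqref{e3}, a sequence with $y_i\in C^iL$ has no component of degree zero. Hence $(x_i)\in[I',I(T)]^{(d)}$. It follows that $[I',I(T)]=\sum_j[I',I(t_j)]$ is not solvable, and we take for $t$ a suitable $t_j$.
\end{proof}

\begin{proposition}\label{two}
If there is a non-solvable nilpotent factorization, there is a critical one with nonzero $\Gamma$-fixed toral elements $s\in A$ and $t\in B_*$ such that $[s,A]=0=[t,B]$.
\end{proposition}
\begin{proof}
Pass to a critical factorization, and apply Lemma \ref{create} with the summands interchanged. We get $L'$ and a toral derivation $s$ of $L'_*$ killing $A'$. The largest $s$-stable subspace $L''$ of $L'$ is a subalgebra containing $A'$ and $(\m')^{p-1}L'$. Hence
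\[L''\rtimes\Bbbk s=(A'\oplus\Bbbk s)+(B'\cap L'')\]
is a nilpotent factorization in which $I(s)$ is not solvable. Proposition \ref{exist}, with $J=I(s)$, gives a critical factorization with a nonzero $\Gamma$-fixed toral element $s$ in the centre of $A$.

Apply Lemma \ref{create} to this factorization. Form the semidirect product of the resulting $L'$ with the abelian Lie algebra $\m'$, where $\epsilon$ acts as $\epsilon t$, and add this copy of $\m'$ to $B'$. Denote its elements by $t(\epsilon)$. Dropping the primes, we have the identities
\[t(\epsilon\epsilon')=\epsilon t(\epsilon'),\qquad[t(\epsilon),B]=0,\qquad\ad t(\epsilon_1)\cdots\ad t(\epsilon_p)=\epsilon_2\cdots\epsilon_p\ad t(\epsilon_1).\]
In any algebra satisfying them put $W=[t(\m),L]$ and $J_t=W+[W,W]$. The last identity shows that $\m^{p-1}L$ lies in the sum of $W$ and the centralizer of $t(\m)$. Therefore $\m^{p-1}[L,W]\subseteq J_t$ and $\m^{2p-2}[L,J_t]\subseteq J_t$. By Lemma \ref{create} and torsion-freeness, Proposition \ref{exist} applies with $J=[I(s),J_t]$. In the critical quotient, $\epsilon\mapsto t(\epsilon)$ is the required element of $B_*$.
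\end{proof}

\section{The two tori generate a finite-dimensional algebra}

Throughout this section $L$ is as in Proposition \ref{two}. Put $\Dd_0=\mathrm{Der}_{\Oo}(L)$ and $\Dd=(\Dd_0)_*$. This is the restricted Lie algebra of the $\Oo$-linear derivations $\delta$ of $L_*$ with $\m^j\delta(L)\subseteq L$ for some $j$. It contains $L_*$ as an ideal.

A nonzero invariant ideal $I$ of $L_*$ contains some $I_d$. So it is not solvable, and \emph{its centralizer in $\Dd$ is zero}: if $\delta(I)=0$, then $\delta(L_*)$ centralizes $I$.

\begin{definition}
An element $\sigma\in\Dd$ is \emph{$A$-central} if it is $\Gamma$-fixed, $[\sigma,A]=0$ and, for some $j$, the operators $\m^j\ad\sigma$ on $\Dd$ belong to the non-unital associative algebra generated by $\ad A$.
\end{definition}

The $A$-central elements form an abelian restricted subalgebra, and they satisfy $[\sigma,\Dd]\subseteq L_*$. Let $T_A$ be the span of the toral ones, and define $T_B$ likewise. Both are nonzero by Proposition \ref{two}. From now on the roles of $A$ and $B$ are symmetric.

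\begin{lemma}\label{tori}
We have $\dim T_A\le c$, and every $A$-central element has some $p^e$-th power in $T_A$.
\end{lemma}
\begin{proof}
Let $Z$ be a finite-dimensional space of $A$-central elements. For large $j$, Proposition \ref{selective}, with the summands interchanged, applies to the abelian algebra $\m^jZ\subseteq\Dd_0$. By torsion-freeness its conclusion holds for $Z$ acting on $L_*$. The smallest $Z$-stable subalgebra of $L_*$ containing $L$ is critical, with the same subspaces $I_d$. So the second assertion follows from Proposition \ref{algebraic}.

If $Z$ is a torus of dimension $q$, this subalgebra has $q$ linearly independent weights. The corresponding weight spaces generate nonzero invariant ideals, whose iterated bracket is nonzero. Hence some word is not $\Sigma_S$-null, with $|S|=q$. Proposition \ref{rank} gives $q\le c$.
\end{proof}

Let $\h\subseteq\Dd$ be the $\Bbbk$-subalgebra generated by $T_A$ and $T_B$. Then $\h=T_A+T_B+[\h,\h]$ and $[\h,\h]\subseteq L_*$. Let $D$ be the centralizer of $\h$ in $L$.

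\begin{lemma}\label{centr}
No nonzero element of $T_B$ centralizes $T_A$. Moreover, $D$ acts nilpotently on $\Dd$.
\end{lemma}
\begin{proof}
An element of $T_B$ centralizing $T_A$ kills $[T_A,L]=[T_A,B]$. So it kills the ideal $I(T_A)$ of $L_*$, and is zero.

If $a+b\in D$, with $a\in A$ and $b\in B$, then $b$ centralizes both tori. Thus $D=D_A+D_B$, where $D_A=D\cap A$ and $D_B=D\cap B$. Now $D_B^c$ kills $[T_A,B]$, so $D_B^{2c}$ kills $I(T_A)$. By the Leibniz rule $D_B^{4c}L_*$ centralizes $I(T_A)$, whence $D_B^{4c+1}\Dd=0$. The same holds for $D_A$, and Lemma \ref{keg} applies.
\end{proof}

Let $\overline A$ be the set of derivations $\delta$ of $\h$ with the following property: for some $j$ and every $\epsilon\in\m^j$, there is $a\in A$ with $[a,h]=\epsilon\delta(h)$ for all $h\in\h$. By torsion-freeness $\overline A$ is a Lie algebra of class at most $c$ that kills $T_A$. Define $\overline B$ likewise.

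The element $a$ above is unique modulo $D_A$ and normalizes $D$. Let $F_i$ be the annihilator of $D^i$ in $\Dd_0$. This is a finite filtration with torsion-free quotients. Put
\[V=\bigoplus_i(F_i/F_{i-1})_*.\]
Then $\overline A$ has a representation $\rho$ on $V$, in which $\epsilon\rho(\delta)$ is induced by $\ad a$. We also write $\rho$ for the analogous representation of $\overline B$, and for the one of $\h$ induced by $\ad$. We have $[\rho(\delta),\rho(h)]=\rho(\delta h)$. If $\rho(h)=0$, then $\ad h$ is nilpotent and, as $\h\subseteq(F_1)_*$, the element $h$ is central in $\h$. In particular $\rho$ is injective on $T_A$ and on $T_B$.

\begin{lemma}\label{factor}
We have $\rho([\h,\h])\subseteq\rho(\overline A)+\rho(\overline B)$ and $\overline A(\h)\subseteq[\h,\h]$.
\end{lemma}
\begin{proof}
Let $x\in[\h,\h]$. For $\epsilon$ in a high power of $\m$, write $\epsilon x=a+b$. Then $[a,T_A]=0$, and $[a,t]=\epsilon[x,t]$ for $t\in T_B$. By the Leibniz rule, for each $h\in\h$ there is $\delta(h)\in\h$, independent of $\epsilon$, with $[a,h]=\epsilon\delta(h)$. It is unique by torsion-freeness. Thus $\delta\in\overline A$, $\ad x-\delta\in\overline B$, and $\rho(x)=\rho(\delta)+\rho(\ad x-\delta)$.

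For toral $t\in T_B$ we have $[a,t]=(\ad t)^{p-1}[a,t]$. So every $\delta\in\overline A$ satisfies $\delta(t)=(\ad t)^{p-1}\delta(t)\in[\h,\h]$, which gives the second assertion.
\end{proof}

\begin{lemma}\label{power}
For every $\delta\in\overline A$, some $p^e$-th power of $\rho(\delta)$ lies in $\rho(T_A)$.
\end{lemma}
\begin{proof}
Let $C$ consist of the $a\in A$ that act on $\h$ as $\epsilon\delta$ for some $\epsilon\in\Oo$. This is an invariant subalgebra, and $C_1=D_A$ is an ideal of it containing $[C,C]$. Let $E$ be the non-unital algebra of operators on $\Dd_0$ generated by $\ad C$. Let $Z_i$ be the smallest submodule of $E$ that contains the products of depth at least $i$ and has torsion-free quotient.

The inverse image, under an $\Oo$-linear map, of a submodule with torsion-free quotient has the same property. It follows that the $Z_i$ are ideals, with $[E,Z_i]+Z_1Z_i\subseteq Z_{i+1}$ and $Z_i=0$ for large $i$. Now $\delta$ defines a $\Gamma$-fixed element of $(E/Z_1)_*$. By repeated use of Lemma \ref{lift}, one of its $p^e$-th powers lifts to a $\Gamma$-fixed element $x\in E_*$.

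We show that some $x^{p^f}$ is a derivation of $\Dd$. Let $X$ be the module of $\Oo$-bilinear maps $\Dd_0\times\Dd_0\to\Dd_0$, with $C^{\oplus3}$ acting as in Proposition \ref{selective}. Let $\mathfrak j$ be the ideal of $U(C^{\oplus3})$ generated by $C_1^{\oplus3}$ and by the elements of type $(1,1,1)$. Let $X_i$ be the annihilator of $\mathfrak j^i$ in $X$. The quotients $X_i/X_{i-1}$ are torsion-free, and the bracket $\mu$ belongs to some $X_i$ by Lemma \ref{calc} 2).

Denote by the indices $0,1,2$ composition on the output and on the two inputs. On $(X_i/X_{i-1})_*$, the element $\delta$ gives commuting operators with $\delta_0=\delta_1+\delta_2$, and $x_l$ acts as $\delta_l^{p^e}$. So $x_0-x_1-x_2$ acts there as zero. For large $f$ we get
\[(x_0^{p^f}-x_1^{p^f}-x_2^{p^f})\mu=(x_0-x_1-x_2)^{p^f}\mu=0,\]
as desired.

The same argument applies to $\mathrm{End}_{\Oo}(\Dd_0)$ and its submodule $\ad A$, which is killed by any product of $c$ elements of type $(1,1)$. It shows that $x^{p^f}$ commutes with $\ad A$ for large $f$.

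Let $\sigma\in\Dd$ be the restriction of $x^{p^f}$ to $L_*$. The derivations $x^{p^f}$ and $\ad\sigma$ of $\Dd$ agree on an ideal with zero centralizer, so they are equal. Hence $\sigma$ is $A$-central, and it induces $\rho(\delta)^{p^{e+f}}$ on $V$. We conclude by Lemma \ref{tori}.
\end{proof}

Consider the subalgebras
\[M_A=\rho(\overline A)+\rho(T_A),\qquad M=M_A+\rho(\h),\qquad M_B=M\cap\big(\rho(\overline B)+\rho(T_B)\big)\]
of $\mathrm{End}(V)$. By Lemma \ref{factor}, $M=M_A+M_B$. Let $\mathfrak a$, $\mathfrak b$ and $\g$ be the restricted subalgebras generated by $M_A$, $M_B$ and $M$. Such a closure is spanned by the iterated $p$-th powers of a basis, and taking it does not change $\gamma_n$ for $n\ge2$. So $\g=\mathfrak a+\mathfrak b$ is a nilpotent factorization.

By Lemma \ref{power}, a finite-dimensional subalgebra of $M_A$ has a finite-dimensional restricted closure, which is $p$-nilpotent modulo $\rho(T_A)$ by Engel's theorem. Thus \emph{every element of $\mathfrak a$ has some $p^e$-th power in $\rho(T_A)$}, and similarly for $\mathfrak b$.

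\begin{proposition}\label{finite}
The algebras $\h$ and $\g$ are finite-dimensional, and $\g$ is solvable.
\end{proposition}
\begin{proof}
Grade $\g$ by $\rho(T_A)$. Then $\g_0=\mathfrak a+\mathfrak b_0$, where $\mathfrak b_0=\mathfrak b\cap\g_0$. The algebra $\mathfrak b_0$ acts nilpotently on $[\rho(T_A),\g]=[\rho(T_A),\mathfrak b]$, hence on the ideal $I=I(\rho(T_A))$. Modulo $I$ the two tori commute, so $\rho([\h,\h])\subseteq I$. Lemma \ref{factor} gives $[M,\rho(\h)]\subseteq I$, and therefore $\gamma_{c+1}(\g)=\gamma_{c+1}(M)\subseteq I$. Thus $\mathfrak b_0$ acts nilpotently on $\g$.

By Proposition \ref{Q}, $\g_0$ is solvable. By Theorem \ref{known} 2), $\g$ satisfies a nontrivial identity, which we may take multilinear.

Next, the chain $P_\alpha$ of Lemma \ref{asc}, from $\mathfrak b_0$ to $\g_0$, consists of restricted subalgebras. An element of $P_{\alpha+1}$ is congruent, modulo the restricted ideal $P_\alpha$, to an element of $\mathfrak a$. So a nonzero $p$-polynomial sends it into $P_\alpha$. By transfinite induction all elements of $\g_0$ are $p$-algebraic. The same holds for every homogeneous $y\in\g$, since $y^p\in\g_0$.

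The algebra $\rho(\h)$ has finitely many homogeneous generators. Filter it by length in these generators. The associated graded algebra satisfies the same multilinear identity. For a commutator $y$ in the generators, a power of $\ad y$ is a combination of lower powers, so the corresponding commutator in the graded algebra is $\ad$-nilpotent. By Theorem \ref{known} 3) the graded algebra is nilpotent, whence $\rho(\h)$ is finite-dimensional.

The kernel of $\rho$ is central in $\h$, so $[\h,\h]$ and $\h$ are finite-dimensional. Then so are $\overline A$, $\overline B$, $\mathfrak a$ and $\mathfrak b$. Finally, $\g$ is solvable by Theorem \ref{known} 1).
\end{proof}

\section{Sums of two nilpotent Lie algebras are solvable}

We keep the previous notation for one more lemma.

\begin{lemma}\label{link}
There are nonzero toral elements $s\in T_A$ and $t\in T_B$ such that $\ad s-\ad t$ generates a nilpotent ideal in the associative algebra of operators on $\Dd$ generated by $\ad s$ and $\ad t$.
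\end{lemma}
\begin{proof}
Suppose that $t\in T_B$ and $\rho(t)\in\g_0$. For toral $s\in T_A$ the element $[s,t]$ is central in $\h$, so $[s,t]=(\ad s)^pt=0$. By Lemma \ref{centr}, $t=0$. Hence $\mathfrak b_0$ is $p$-nilpotent, and $\g_0/\rho(T_A)$ is a sum of two $p$-nilpotent subalgebras. Engel's theorem and Lemma \ref{keg}, applied to a faithful finite-dimensional restricted module, show that $\g_0/\rho(T_A)$ is $p$-nilpotent.

Let $\mathfrak u$ be the largest $p$-nilpotent restricted ideal of $\g$. The algebra $\g/\mathfrak u$ is nonzero and solvable, so it has a nonzero abelian ideal. The $p$-th powers of the elements of this ideal are central, and they are not all $p$-nilpotent. Therefore $\g/\mathfrak u$ has a nonzero central toral element.

Lift this element to $\g_0$ and take a high $p$-power. We find that it is the class of $\rho(s)$ for some $s\in T_A$, which is toral because $\rho(T_A)\cap\mathfrak u=0$. By symmetry it is also the class of $\rho(t)$ for a toral $t\in T_B$. Thus $\rho(s)-\rho(t)$ lies in the ideal $\mathfrak u$, which acts nilpotently on $V$. The assertion follows, since the filtration $(F_i)$ is finite.
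\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For every odd prime $p$ and every $c\ge1$ there is an integer $d(p,c)$ with the following property. A Lie algebra over a field of characteristic $p$ that is the sum of two nilpotent subalgebras of class at most $c$ is solvable, of derived length at most $d(p,c)$.
\end{theorem}
\begin{proof}
Otherwise, regard algebras of unbounded derived length as $\F$-algebras, take their product, and extend scalars to $\Bbbk$. This gives a non-solvable nilpotent factorization. Let $L$ be as in Proposition \ref{two}, and let $s,t$ be as in Lemma \ref{link}.

Consider the idempotents $e_s=(\ad s)^{p-1}$ and $e_t=(\ad t)^{p-1}$ on $\Dd$. Put
\[W=e_s\Dd=[s,L_*],\qquad n=e_s(t)\in W.\]
By Lemma \ref{link} the operator $e_se_t$ is unipotent on $W$, so $W=e_s[L_*,t]$. We have $[L,t]=[A,t]$, and $e_s$ commutes with $\ad A$. Hence
\begin{equation}\label{orbit}
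\text{for every }w\in W\text{ there is }j\text{ with }\m^jw\subseteq[A,n].
\end{equation}
Take $w=n$. For every $\epsilon$ in a fixed power of $\m$ we obtain $a\in A$ with $[a,n]=\epsilon n$. Call the operators $\ad a-\epsilon$ so obtained \emph{special}. Such an operator sends $[a',n]$ to $[[a,a'],n]$. By \eqref{orbit} and torsion-freeness, any product of $c$ special operators kills $W$.

For $l=2,3$ consider the $A$-equivariant map $\mu_l=e_s\circ w_l\colon W^{\ot l}\to W$. If $\theta=\ad a-\epsilon$ is special, and $\theta_i$ is its action on the $i$-th argument, then
\[(l-1)\epsilon\,\mu_l=\theta\circ\mu_l-\mu_l\circ(\theta_1+\dots+\theta_l).\]
Apply this equality $4c$ times. Each resulting term has at least $c$ special operators in one position, so it vanishes. As $p$ is odd, $l-1$ is invertible, and torsion-freeness gives $\mu_2=\mu_3=0$.

From $\mu_2=0$ we see that $[W,W]$ centralizes $s$, so $[[W,W],W]\subseteq W$. Then $\mu_3=0$ gives $[[W,W],W]=0$. The nonzero invariant ideal $I(s)=W+[W,W]$ of $L_*$ is therefore nilpotent, a contradiction.
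\end{proof}

\begin{remark}\label{char2}
By \cite{Pet88}, characteristic $2$ must be excluded. For a restricted example, let $L$ consist of the symmetric $3\times3$ matrices of trace zero in characteristic $2$. Let $A$ be its diagonal subalgebra, and let $B$ be the annihilator of the vector $(1,1,1)$. Then $L=A\oplus B$ as a vector space, and both summands are closed under squaring. Here $A$ is abelian, while $B\cong\mathfrak{sl}_2$ has class $2$. The matrices in $L$ with zero diagonal form a nonzero perfect subalgebra.
\end{remark}

\section{Nilpotency and solvability of primitive Hopf braces}

Recall that a Hopf brace consists of Hopf algebras $H^{\cdot}$ and $H^{\bullet}$ on the same coalgebra, with
\[a\bullet(b\cdot b')=(a_1\bullet b)\cdot\mathcal S(a_2)\cdot(a_3\bullet b'),\]
where $\mathcal S$ is the antipode of $H^{\cdot}$. We call it \emph{primitive} if both algebras are generated by primitive elements. Nilpotency and solvability of a cocommutative Hopf algebra refer to the Huq commutator. For normal Hopf subalgebras $X$ and $Y$, this is generated by the elements $x_1y_1\mathcal S(x_2)\mathcal S(y_2)$ with $x\in X$ and $y\in Y$ \cite{GSV}.

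\begin{theorem}\label{braces}
For a field of characteristic $p>0$ the following are equivalent:
\begin{itemize}
\item[1)] $p$ is odd;
\item[2)] every Lie algebra that is the sum of two nilpotent subalgebras is solvable;
\item[3)] for every primitive Hopf brace with $H^{\bullet}$ nilpotent, $H^{\cdot}$ is solvable.
\end{itemize}
In this case, if $H^{\bullet}$ has class at most $c$, then $H^{\cdot}$ has derived length at most $d(p,c)$.
\end{theorem}
\begin{proof}
The equivalence of 1) and 2) is given by Theorem \ref{main} and Remark \ref{char2}.

Let $p$ be odd, and let $P_{\cdot}$ and $P_{\bullet}$ be the Lie algebras of primitive elements for the two products. For primitive $x,y$ the Hopf commutator above is the Lie bracket, so $P_{\bullet}$ has class at most $c$. The action $a\rightharpoonup b=\mathcal S(a_1)\cdot(a_2\bullet b)$ makes $H^{\cdot}$ a module algebra and a module coalgebra over $H^{\bullet}$ \cite{AGV}. Hence $P_{\bullet}$ acts on $P_{\cdot}$ by derivations. As in \cite{GS}, the formula $a\bullet b=a_1\cdot(a_2\rightharpoonup b)$ gives
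\[[x,y]_{\bullet}=[x,y]_{\cdot}+(x\rightharpoonup y)-(y\rightharpoonup x).\]
Thus $P_{\cdot}\rtimes P_{\bullet}$ is the sum of the subalgebras $\{(0,x)\}$ and $\{(x,x)\}$, both isomorphic to $P_{\bullet}$. By Theorem \ref{main}, $P_{\cdot}$ has derived length at most $d(p,c)$. The terms of its derived series generate normal Hopf subalgebras of $H^{\cdot}$ with commutative successive quotients. This proves 3) and the bound.

For $p=2$, take the restricted enveloping algebra $H^{\cdot}=u(L)$ of the algebra in Remark \ref{char2}. It is not solvable. Multiplication $u(A)\ot u(B)\to u(L)$ is an isomorphism of coalgebras, and $(ab)\bullet h=ahb$ defines a primitive Hopf brace. Its multiplicative Hopf algebra is $u(A)\ot u(B)^{\mathrm{op}}$, which has class $2$.
\end{proof}

\begin{remark}
The proof gives no explicit value of $d(p,c)$. It depends on $p$-th powers, so it does not cover characteristic $0$. It also leaves open the corresponding question for products of two nilpotent groups of odd order.
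\end{remark}

\end{document}
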